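\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
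\newcommand{\vp}{\varphi}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Exponential mixing without focal points]{Exponential mixing of equilibrium states for geodesic flows over manifolds without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a closed smooth rank 1 manifold without focal points, of any dimension, the equilibrium state of a H\"older potential with a pressure gap is exponentially mixing. The potential may also contain a multiple of the geometric potential. In particular, the measure of maximal entropy of every such manifold is exponentially mixing. These measures also satisfy the central limit theorem.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold of dimension at least two that has rank 1 and no focal points, and $(f_t)_{t\in\R}$ is its geodesic flow on $T^1M$. Every closed rank 1 manifold of nonpositive curvature is an example. The flow fails to be hyperbolic on the singular set $\Sing$, which consists of the vectors whose geodesic carries a nonzero parallel orthogonal Jacobi field. The complement of $\Sing$ is the regular set $\Reg$.

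We consider potentials of the form
\begin{equation}\label{eq:potential}
\vp=\vp_0+q\vp^u,\qquad \vp_0\colon T^1M\to\R\text{ H\"older},\quad q\in\R,
\end{equation}
where $\vp^u$ is the geometric potential. Such a potential has a \emph{pressure gap} if $P(\Sing,\vp)<P(\vp)$. For $q=0$, Chen, Kao, and Park \cite[Theorems A and B]{CKP19} proved that a potential with a pressure gap has a unique equilibrium state, which is fully supported and has the $K$-property. Under the same hypothesis we obtain an exponential rate of mixing.

\begin{thmx}\label{thm:A}
Let $\vp$ be a potential of the form \eqref{eq:potential} with a pressure gap. Then $\vp$ has exactly one equilibrium state $\mu_\vp$, and it is fully supported. For every $\alpha\in(0,1]$ there are $C,c>0$ such that
\[
\Big|\int g_1\cdot(g_2\circ f_t)\,d\mu_\vp-\int g_1\,d\mu_\vp\int g_2\,d\mu_\vp\Big|\le Ce^{-ct}\|g_1\|_{C^\alpha}\|g_2\|_{C^\alpha}
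\]
for all $\alpha$-H\"older functions $g_1,g_2$ on $T^1M$ and all $t\ge0$.
\end{thmx}

There is no assumption on the dimension, on pinching, or on the structure of $\Sing$. The pressure gap is necessary, since without it $\Sing$ carries an equilibrium state.

In nonpositive curvature, uniqueness is due to Knieper \cite{Kni98} for $\vp=0$, and to Burns, Climenhaga, Fisher, and Thompson \cite{BCFT18} for H\"older potentials and multiples of $\vp^u$ with a pressure gap. Call and Thompson \cite{CT19} proved the $K$-property of these measures, and Araujo, Lima, and Poletti \cite{ALP24} proved the Bernoulli property. For results beyond nonpositive curvature, see also \cite{CKP18,Wu21,Wu24}. These results give no rate of mixing. To our knowledge, none was known in general for the measure of maximal entropy, even on nonpositively curved surfaces.

Rates are known when the flow is Anosov. Dolgopyat \cite{Dol98} proved exponential mixing for negatively curved surfaces, and Liverani \cite{Liv04} for the volume of any contact Anosov flow. Stoyanov treated the Gibbs measures of contact Anosov flows, first under a large deviation hypothesis on Pesin sets \cite{Sto17} and then without it \cite{Sto25}. Thus the case $\Sing=\emptyset$ of Theorem \ref{thm:A} is his, although we do not use his work. For nonuniformly hyperbolic diffeomorphisms, Buzzi, Crovisier, and Sarig \cite{BCS25} derive exponential mixing from strong positive recurrence, a condition analogous to the pressure gap. For flows such a condition is not enough, because one must also produce cancellation in the flow direction.

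The construction behind Theorem \ref{thm:A} has a second consequence.

\begin{thmx}\label{thm:B}
In the setting of Theorem \ref{thm:A}, let $g$ be H\"older with $\int g\,d\mu_\vp=0$. Then the law of $T^{-1/2}\int_0^Tg\circ f_t\,dt$ under $\mu_\vp$ converges, as $T\to\infty$, to a centered and possibly degenerate normal law.
\end{thmx}

The closest earlier result is that of Thompson and Wang \cite{TW20}, an asymptotic central limit theorem for measures built from closed geodesics that converge to Knieper's measure.

The zero potential has a pressure gap by \cite[Theorem C]{CKP19}. On surfaces, $q\vp^u$ has a unique and fully supported equilibrium state for $q<1$ by \cite[Theorem C]{CKP18}, so it has a pressure gap as well.

\begin{cor}
The following measures are exponentially mixing and satisfy the central limit theorem:
\begin{enumerate}[font=\normalfont]
\item the measure of maximal entropy;
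\item the equilibrium state of $q\vp^u$ for every $q<1$, if $M$ is a surface.
\end{enumerate}
\end{cor}

The endpoint $q=1$ behaves differently. Lima, Matheus, and Melbourne \cite{LMM21,LMM25} obtained polynomial bounds for the Liouville measure on special nonpositively curved surfaces. In the finitely smooth examples of \cite{LMM25}, some correlations are not $o(1/t)$.

The proof has three parts. First we represent $\mu_\vp$ by independent random elements of $\pi_1(M)$ with an exponential moment. For this we build a free semigroup, by a chaining argument modeled on the nice sets of Rivera-Letelier \cite{RL07}, and then apply the expansion of Fortuin and Kasteleyn \cite{FK72}. Regenerative representations of Gibbs states go back to Lalley \cite{Lal86} and Berbee \cite{Ber87}; for Patterson--Sullivan measures, see also the appendix to \cite{LNP19}.

The second part controls the distortion of the mixed second derivative of the distance function. It replaces both pinching and large deviations for Lyapunov exponents, which can fail for general cocycles \cite{GS19}. As in Yomdin's work \cite{Yom87}, we use that a contraction shrinks derivatives of high order much faster than those of low order. This is why the metric is assumed smooth.

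The third part is a Dolgopyat estimate \cite{Dol98}, in the form of a fractal uncertainty principle. It adapts the induction on scales of Dyatlov and Jin \cite{DJ18}, extended to higher dimensions in \cite{BLT23}, to scales given by stopping times.

Section \ref{sec:geo} constructs the semigroup. Section \ref{sec:thermo} proves uniqueness and the independent representation, and Section \ref{sec:dist} contains the distortion estimate. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:A} and \ref{sec:B}. The positive constants $C$ and $c$ may change from line to line.

\section{Geometry}\label{sec:geo}

\subsection{Manifolds with no focal points}

Let $\wt M$ be the universal cover and $\G$ its deck group. Distinct points $x,y\in\wt M$ are joined by a unique geodesic segment $[x,y]$, whose initial unit vector we call $\xi(x,y)$. We use the following known facts; see \cite{Esc77,Pes77} and \cite[Section 2]{CKP19}.

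\begin{enumerate}[label=(G\arabic*)]
\item The second fundamental forms $U^u(\xi)\ge0$ and $U^s(\xi)=-U^u(-\xi)$ of the horospheres are continuous in $\xi$. A vector $\xi$ is regular if and only if $U^u(\xi)-U^s(\xi)$ is positive definite, or equivalently no nonzero orthogonal Jacobi field along its geodesic is bounded. An orthogonal Jacobi field that is bounded in forward time has nonincreasing norm. On $\xi(x,y)^\perp$, the Hessian of $d(\cdot,y)$ is at least $-U^s(\xi(x,y))$.
\item Any two geodesics $\gamma,\gamma'\colon[0,1]\to\wt M$ satisfy
\[
d(\gamma(t),\gamma'(t))\le d(\gamma(0),\gamma'(0))+d(\gamma(1),\gamma'(1))
\]
\cite[Proposition 2.8]{Kat82}.
\item The flow is topologically transitive \cite[Theorem 3.2]{Hur86}. As it preserves volume, some vector has dense forward and backward orbits. The entropy map is upper semi-continuous \cite{LW16}, so every continuous potential has an ergodic equilibrium state.
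\end{enumerate}

We take $\vp^u=-\operatorname{tr}U^u$. The definition through the Sasaki Jacobian differs from this one by the flow derivative of a continuous function, which affects neither pressures nor equilibrium states.

Let $A(t)$ be the Jacobi tensor along $[x,y]$ with $A(0)=0$ and $A'(0)=I$, and let $t=d(x,y)$. The differential of $y\mapsto\xi(x,y)$ vanishes in the radial direction and equals $A(t)^{-1}$ in the normal directions. As there are no focal points, $|A(t)^{-1}|$ decreases in $t$. It tends to zero uniformly. Otherwise a limit would give a nonzero Jacobi field that vanishes at $0$ and is bounded in forward time, against (G1). Hessian comparison, Gronwall's inequality, and the inverse function theorem now give the following.

\begin{enumerate}[label=(G4)]
\item For $t=d(x,y)\ge\operatorname{inj}(M)$, the map $\xi(x,y)$ has bounded first derivatives, and its derivative in $y$ tends to zero uniformly as $t\to\infty$. Moreover $|A(t)|\le e^{Ct}$, and the derivatives of $d$ of order at most $r$ are bounded by $e^{C_rt}$.
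\end{enumerate}

\subsection{A free semigroup}

Fix a regular vector that is not periodic. Let $\xi_0\in T^1\wt M$ be a lift of it, based at $o$. We identify a small ball in $\xi_0^\perp$ with its image under $\exp_o$. For $g\in\G\setminus\{\id\}$ and $x,y$ in this ball, put
\[
|g|=d(o,go),\qquad g^+=\xi(o,go),\qquad g^-=-\xi(o,g^{-1}o),\qquad \ell_g(x,y)=d(x,gy).
\]
Let $\G_\rho$ be the set of $g\ne\id$ with $|g^+-\xi_0|<\rho$ and $|g^--\xi_0|<\rho$. Since our vector is not periodic, $\min_{g\in\G_\rho}|g|\to\infty$ as $\rho\to0$.

In the next lemma $\rho\to0$. A hypothesis $O(\rho)$ allows any fixed implied constant, and the conclusions are uniform once that constant is given.

\begin{lem}\label{lem:cross}
There are $c_0\in(0,1]$ and $C_0\ge1$, independent of the implied constants, such that the following hold.
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item Let $g,h\in\G_{O(\rho)}$ and $|x|,|y|=O(\rho)$. On $\{|z|\le\sqrt\rho\}$, the function $z\mapsto\ell_g(x,z)+\ell_h(z,y)$ has Hessian at least $c_0$, and it has a critical point $m=m_{g,h}(x,y)$ with
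\[
c_0|m|\le|g^--\xi_0|+|h^+-\xi_0|+o(\rho).
\]
The segment $[x,ghy]$ passes through $gm$.
\item For such $g,h$ we have $(gh)^+=g^++o(\rho)$, $(gh)^-=h^-+o(\rho)$, and $|gh|=|g|+|h|+O(\rho)$.
\item Suppose a geodesic is tangent first to $g\xi$ and then to $g'\xi'$, where $g\ne g'$ are in $\G$ and $\xi,\xi'$ are $O(\rho)$-close to $\xi_0$. Then $k=g^{-1}g'$ satisfies
\[
|k^+-\xi_0|\le C_0d(\xi,\xi_0)+o(\rho),\qquad |k^--\xi_0|\le C_0d(\xi',\xi_0)+o(\rho).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (G4), the vectors $\xi(z,hy)$ and $-\xi(z,g^{-1}x)$ tend to $\xi_0$. The Christoffel symbols at $z$ tend to zero. So by (G1) the Hessian is at least $U^u(\xi_0)-U^s(\xi_0)-o(1)$. By (G4), the gradient at $0$ is the projection of $g^--h^++o(\rho)$ to $\xi_0^\perp$. Strong convexity gives $m$ and its bound. At $m$, the incoming and outgoing unit vectors have the same tangential component and point to the same side of the hypersurface, so they are equal.

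(b) Apply (a) with $x=y=0$. Then $(gh)^+=\xi(o,gm)$ with $|m|=O(\rho)$, and (G4) gives the first statement. The second is symmetric. The third follows from $|gh|=\ell_g(0,m)+\ell_h(m,0)$.

(c) If $x,x'$ are the base points of $\xi,\xi'$, then $\xi=\xi(x,kx')$ and $\xi'=-\xi(x',k^{-1}x)$. By (G4), $k\in\G_{O(\rho)}$. Hence $|k|\to\infty$, and a second application of (G4) gives the claim.
\end{proof}

Let $\Sigma$ be the closed ball of radius $5\rho/c_0$ in $\xi_0^\perp$. A \emph{$w$-segment} is a geodesic segment from $\Sigma$ to $w\Sigma$. Let $\wt W\subset T^1\wt M$ be the open ball of radius $\rho/(2C_0)$ about $\xi_0$, and let $W$ be its projection to $T^1M$.

\begin{prop}\label{prop:free}
For small $\rho$ there is a free semigroup $S$ with $\G_\rho\subset S\subset\G_{2\rho}$ and the following property. If $w\in S$ and a $w$-segment is tangent to a vector in $g\wt W$, where $g\notin\{\id,w\}$, then $g\in S$ and $g^{-1}w\in S$.
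\end{prop}

\begin{proof}
Let $\widehat\G$ be the semigroup generated by $\G_{3\rho}$. Lemma \ref{lem:cross}(b) and induction on the number of factors give $\widehat\G\subset\G_{4\rho}$. Indeed, we split off the first factor to estimate $g^+$ and the last to estimate $g^-$, so the errors do not accumulate.

We need a cancellation rule. Suppose $g,h,g',h'\in\G_{5\rho}$ satisfy $gh=g'h'$, $g\ne g'$, and $|g|\le|g'|$. Then $k=g^{-1}g'$ satisfies
\begin{equation}\label{eq:cancel}
k^+=h^++o(\rho),\qquad k^-=(g')^-+o(\rho).
\end{equation}
To see this, note that $[o,gho]$ passes $O(\rho)$-close to $g\xi_0$ and to $g'\xi_0$. By Lemma \ref{lem:cross}(c), either $k$ or $k^{-1}$ lies in $\G_{O(\rho)}$. The second case would give $|g|=|g'k^{-1}|>|g'|$. Now apply Lemma \ref{lem:cross}(b) to $h=kh'$ and $g'=gk$.

Put $B^\pm=\{h\in\widehat\G:|h^\pm-\xi_0|<\rho\}$. Make $\widehat\G\cup\{\id\}$ into an undirected graph with edges $\{g,gh\}$ for $h\in B^+$, and let $S^+$ be the component of $\id$. Define $S^-$ in the same way from the edges $\{g,hg\}$ for $h\in B^-$. Translating paths shows that, for $g\in\widehat\G$,
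\begin{equation}\label{eq:unitary}
g\in S^+\iff gh\in S^+\quad(h\in S^+),\qquad g\in S^-\iff hg\in S^-\quad(h\in S^-).
\end{equation}

\smallskip\noindent\textbf{Claim.} If $g_0,\dots,g_n$ is a simple path in the first graph, with $n\ge1$ and $|g_0|=\min_l|g_l|$, then $k=g_0^{-1}g_n$ lies in $\G_{5\rho}$ and $|k^+-\xi_0|<2\rho$.

\smallskip
We use induction on $n$. Minimality forces $g_1=g_0h$ with $h\in B^+$. Let $g_l$ be the shortest of $g_1,\dots,g_n$. Applying the inductive hypothesis to the paths from $g_l$ to $g_1$ and to $g_n$, we see that $k_1=g_l^{-1}g_1$ and $k_2=g_l^{-1}g_n$ lie in $\G_{5\rho}\cup\{\id\}$. Since $g_0h=g_lk_1$, the element $k_0=g_0^{-1}g_l$ lies in $\G_{5\rho}$ and satisfies $k_0^+=h^++o(\rho)$. This is trivial if $k_1=\id$, follows from Lemma \ref{lem:cross}(b) if $g_0=\id$, and follows from \eqref{eq:cancel} otherwise. Thus $k=k_0k_2\in\G_{6\rho}$ and $k^+=h^++o(\rho)$. Finally, $g_n=g_0k$ gives $k^-=g_n^-+o(\rho)$. This proves the claim.

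Set $S=(S^+\cap S^-)\setminus\{\id\}$. It contains $\G_\rho$, and it is a semigroup by \eqref{eq:unitary}. The claim with $g_0=\id$, and its mirror image for $S^-$, give $S\subset\G_{2\rho}$.

Suppose $gh=g'h'$ in $S$ with $g\ne g'$ and $|g|\le|g'|$. By \eqref{eq:cancel}, $k=g^{-1}g'\in\G_{3\rho}$. Since $kh'=h$ and $gk=g'$, \eqref{eq:unitary} gives $k\in S$, so $g'$ is decomposable. Hence factorizations into indecomposable elements are unique. They exist because factors are shorter than their product. So $S$ is free.

For the last property, put $h=g^{-1}w$. Lemma \ref{lem:cross}(c) gives $g,h\in\G_{O(\rho)}$ with $|g^--\xi_0|<\rho$ and $|h^+-\xi_0|<\rho$. Lemma \ref{lem:cross}(b) then gives $g,h\in\G_{3\rho}$. Thus $g\in B^-\subset S^-$ and $h\in B^+\subset S^+$, and \eqref{eq:unitary} yields $g,h\in S$.
\end{proof}

We call the free generators of $S$ \emph{letters}. If $a$ is a letter, then the projection of an $a$-segment can lie in $W$ only within time $1$ of its endpoints.

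\subsection{Derivatives of the distance function}

For $w\in S$ let $\psi_w=\partial_x\partial_y\ell_w$, a matrix-valued function on $\Sigma^2$. Put
\[
D(w)=c_0^{-1}\sup_{\Sigma^2}|\psi_w|,\qquad\lambda=1/20,
\]
where $|\cdot|$ is the operator norm. We now fix $\rho$, small enough for the finitely many uses of Lemma \ref{lem:cross} in this paper. We also require that $\operatorname{diam}\Sigma\le\min(1,\operatorname{inj}M)/10$, and that $|w|\ge10$ and $D(w)\le\lambda$ for all $w\in S$. The last condition is possible by (G4). The norm $\|\cdot\|_{C^r}$ is the maximum of the supremum norms of the derivatives of order at most $r$.

For $v,u\in S$, the map $m=m_{v,u}$ sends $\Sigma^2$ into $\Sigma$. Let $H\ge c_0$ be the Hessian from Lemma \ref{lem:cross}(a) at $m$. Differentiating the critical point equation gives
\begin{equation}\label{eq:chain}
\begin{gathered}
\partial_xm=-H^{-1}\psi_v(x,m)^{T},\qquad\partial_ym=-H^{-1}\psi_u(m,y),\\
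\psi_{vu}(x,y)=\psi_v(x,m)\,\partial_ym=(\partial_xm)^{T}\psi_u(m,y).
\end{gathered}
\end{equation}
Therefore
\begin{equation}\label{eq:contract}
|\partial_xm|\le D(v),\qquad|\partial_ym|\le D(u),\qquad D(vu)\le D(v)D(u).
\end{equation}

For $v,w,u\in S$ define $G_{v,w,u}\colon\Sigma^2\to\Sigma^2$ by $G_{v,w,u}(x,y)=(z,z')$, where $[x,vwuy]$ passes through $vz$ and $vwz'$. Then $G_{v'v,w,uu'}=G_{v,w,u}\circ G_{v',vwu,u'}$. The point $(z,z')$ is the critical point of
\begin{equation}\label{eq:three}
\ell_v(x,z)+\ell_w(z,z')+\ell_u(z',y),
\end{equation}
whose Hessian lies between $c_0/2$ and $C$. This Hessian times $\nabla G_{v,w,u}$ equals $-\operatorname{diag}(\psi_v^T,\psi_u)$. Our segments cross $\Sigma$ almost orthogonally, so (G4) provides $\Lambda\ge1$ with
\begin{equation}\label{eq:lower}
\begin{gathered}
|\psi_w^{-1}|\le e^{\Lambda|w|},\qquad|(\partial_xm_{v,u})^{-1}|\le e^{\Lambda|v|},\qquad|(\partial_ym_{v,u})^{-1}|\le e^{\Lambda|u|},\\
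|(\nabla G_{v,w,u})^{-1}|\le e^{\Lambda(|v|+|u|)}.
\end{gathered}
\end{equation}
By path lifting, $G_{v,w,u}(\Sigma^2)$ contains a ball of radius $ce^{-\Lambda(|v|+|u|)}$.

\begin{lem}\label{lem:monge}
Let $w\in S$ and $v,v',u,u'\in S\cup\{\id\}$, and put
\[
\Delta=|vwu|+|v'wu'|-|vwu'|-|v'wu|.
\]
Let $[o,vwuo]$ pass through $vx$ and $vwy$, where $x,y\in\Sigma$, and define $x',y'$ likewise from $v',u'$. Then $|\Delta|\le D(w)$, and
\[
\Delta\ge\int_0^1\!\!\int_0^1\big\langle x'-x,\ \psi_w\big(x+s(x'-x),y+t(y'-y)\big)(y'-y)\big\rangle\,ds\,dt.
\]
\end{lem}

\begin{proof}
Bound $|vwu'|$ by the length of the broken geodesic through $vx$ and $vwy'$, and bound $|v'wu|$ similarly. This gives $\Delta\ge\ell_w(x,y)+\ell_w(x',y')-\ell_w(x,y')-\ell_w(x',y)$, which is the stated integral. In particular $\Delta\ge-D(w)$. Exchanging $u$ and $u'$ gives $\Delta\le D(w)$.
\end{proof}

We have no uniform bound on higher derivatives along long excursions near $\Sing$. The next lemma shows that such excursions do no harm when they are far from the ends of a product.

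\begin{lem}\label{lem:tame}
For each $r\ge1$ there is $\ep_r\in(0,1)$, and for each $t_0>0$ there is then $Q$, such that the following holds. Let $w=w_1\cdots w_n$ with $w_k\in S$, put $\delta_k=\min(k,n-k)$, and suppose that
\begin{equation}\label{eq:tame}
|w_k|\le t_0+\ep_r\delta_k\qquad(1\le k\le n).
\end{equation}
Let $x_k(x,y)\in\Sigma$ be such that $[x,wy]$ passes through $w_1\cdots w_kx_k$. Then $|\nabla^lx_k|\le Qe^{-\delta_k}$ for $1\le l\le r+1$, and $\|\psi_w\|_{C^r}\le Q$.
\end{lem}

\begin{proof}
The case $l=1$ is \eqref{eq:contract}. Let $l\ge2$ and assume the bound for lower orders. For $0<k<n$, differentiate the identity
\[
\partial_y\ell_{w_k}(x_{k-1},x_k)+\partial_x\ell_{w_{k+1}}(x_k,x_{k+1})=0
\]
$l$ times. This gives
\[
|\nabla^lx_k|\le\lambda\big(|\nabla^lx_{k-1}|+|\nabla^lx_{k+1}|\big)+R_k.
\]
Each term of $R_k$ is a derivative of $\ell_{w_k}$ or $\ell_{w_{k+1}}$ applied to at least two lower order derivatives of $x_{k-1},x_k,x_{k+1}$. Choose $\ep_r\le1/C_{r+2}$. Then (G4) and \eqref{eq:tame} give $R_k\le Ce^{\delta_k}e^{-2\delta_k}$. Since $\nabla^lx_0=\nabla^lx_n=0$, the number $X=\max_ke^{\delta_k}|\nabla^lx_k|$ satisfies $X\le2e\lambda X+C$. Hence $X\le2C$. The bound on $\psi_w$ follows from $\partial_x\ell_w(x,y)=(\partial_x\ell_{w_1})(x,x_1)$.
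\end{proof}

By (G3) and Lemma \ref{lem:cross}(c), we can fix $a_*\in\G_{\rho/2}$. Put $\cB_w=G_{a_*,w,a_*}(\Sigma^2)$. This set contains a ball whose radius does not depend on $w$.

\begin{lem}\label{lem:dense}
For every $\ep>0$ there is a finite set $\cE\subset S$ with the following property. For all $w\in S$ and $z\in\cB_w$ there are $v,u\in\cE$ with $G_{v,w,u}(\Sigma^2)\subset B(z,\ep)$.
\end{lem}

\begin{proof}
Let $x,y\in\Sigma$. By (G3) there are $u_n\in\G$ and geodesic segments, of length tending to infinity, that start $1/n$-close to $\xi(x,a_*y)$ and end $1/n$-close to $u_n\xi_0$. For large $n$ they pass $O(\rho)$-close to $a_*\xi_0$. Lemma \ref{lem:cross}(c) shows that $k=a_*^{-1}u_n$ lies in $\G_{O(\rho)}$ with $|k^--\xi_0|<\rho/2$. Hence $u_n=a_*k\in\G_\rho\subset S$. By (G4), $\xi(x,u_ny')\to\xi(x,a_*y)$ uniformly in $y'\in\Sigma$.

Let $\ep'>0$. By compactness there is a finite $\cE\subset S$ such that, for all $x,y\in\Sigma$, some $u\in\cE$ satisfies $|\xi(x,uy')-\xi(x,a_*y)|<\ep'$ for all $y'\in\Sigma$. Enlarge $\cE$ so that the same holds in backward time. A point $z\in\cB_w$ is critical for \eqref{eq:three} with $v=u=a_*$ and some pair of endpoints. So there are $v,u\in\cE$ for which the gradient of \eqref{eq:three} at $z$ is $O(\ep')$, for all endpoints. Strong convexity completes the proof.
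\end{proof}

\subsection{Coding geodesics}

Let $\sigma$ be the left shift on $S^\Z$. For $\om\in S^\Z$ write $\om_{i,j}=\om_{i+1}\cdots\om_j$. We split $\om$ into its \emph{past} $\zeta=(\om_n)_{n\le0}$ and its \emph{future} $\eta=(\om_n)_{n\ge1}$.

By \eqref{eq:contract}, the nested sets $m_{\om_{-n,0},\om_{0,n}}(\Sigma^2)$ have diameter $O(\lambda^n)$. Call their common point $x_0(\om)$. The segments $[\om_{-n,0}^{-1}o,\om_{0,n}o]$ converge to a unit speed geodesic $\gamma_\om$ with $\gamma_\om(0)=x_0(\om)$, which passes through $\om_1x_0(\sigma\om)$. Define
\begin{gather*}
\tau(\om)=\lim_{n\to\infty}\big(|\om_{0,n}|-|\om_{1,n}|\big),\qquad
\beta(\om)=\lim_{n\to\infty}\big(\ell_{\om_{0,n}}(x_0(\om),0)-|\om_{0,n}|\big),\\
\Theta(\zeta,\eta)=\lim_{m,n\to\infty}\big(|\om_{-m,n}|-|\om_{-m,0}|-|\om_{0,n}|\big).
\end{gather*}
These limits converge at the rate $\lambda^n$, or $\lambda^m+\lambda^n$ for $\Theta$. For $\tau$ and $\Theta$ this is Lemma \ref{lem:monge}. For $\beta$ it follows from $\partial_x\ell_{wu}(x,0)=\partial_x\ell_w(x,0)+O(D(w))$.

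The function $\tau$ depends only on the future. Its Birkhoff sums $\tau_n$ lie in $[|\om_{0,n}|-1,|\om_{0,n}|]$, and Lemma \ref{lem:monge} gives
\begin{gather}
\tau_n(\sigma^{-n}\om)=|\om_{-n,0}|+\Theta(\zeta,\eta)+O(\lambda^n),\label{eq:roof1}\\
|\tau_n(\om)-\tau_n(\om')|\le\lambda^k\quad\text{if $\om,\om'$ agree on $[1,n+k]$, $k\ge0$.}\label{eq:roof2}
\end{gather}

Let $\Pi\om\in T^1M$ be the projection of $\dot\gamma_\om(\beta(\om))$. The definitions give $\ell_{\om_1}(x_0(\om),x_0(\sigma\om))=\tau(\om)+\beta(\om)-\beta(\sigma\om)$, so $f_{\tau(\om)}\Pi\om=\Pi\sigma\om$. If $\om,\om'$ agree on $[1-k,1+k]$, then (G2) gives
\begin{equation}\label{eq:fellow}
d(f_t\Pi\om,f_t\Pi\om')\le C\lambda^k\qquad(0\le t\le|\om_1|).
\end{equation}

Let $p$ be a probability on $S$ with $\sum p(w)|w|<\infty$, and let $\EE$ denote expectation for $\PP=p^\Z$. We obtain a flow-invariant probability $\mu_p$ on $T^1M$ by setting
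\[
\int g\,d\mu_p=\frac1{\EE\tau}\,\EE\int_0^{\tau(\om)}g(f_t\Pi\om)\,dt.
\]

\section{Thermodynamic formalism}\label{sec:thermo}

In this section we prove the following representation.

\begin{thm}\label{thm:iid}
Let $\vp$ be as in Theorem \ref{thm:A}. Then $\vp$ has a unique equilibrium state, and it is fully supported. It equals $\mu_p$ for a probability $p$ on $S$ such that $p(w)>0$ for all $w\in S$ and $\sum_wp(w)e^{\ep|w|}<\infty$ for some $\ep>0$.
\end{thm}

After subtracting a constant, we assume that $P(\vp)=0$.

\subsection{Weights on the semigroup}

Put $\Phi(\om)=\int_0^{\tau(\om)}\vp(f_t\Pi\om)\,dt$.

\begin{lem}\label{lem:var}
There is $\theta\in(0,1)$ such that $|\Phi(\om)-\Phi(\om')|\le C|\om_1|\theta^k$ whenever $\om,\om'$ agree on $[1-k,1+k]$.
\end{lem}

\begin{proof}
For $\vp_0$ this follows from \eqref{eq:roof2} and \eqref{eq:fellow}. For $\vp^u$ we use a square root estimate of the kind found in \cite{GW99}. We may assume $k\ge1$. Let $l=\lceil k/2\rceil$, and let $t_1<0$ be the time at which $\gamma_\om$ crosses $\om_{-l,0}^{-1}\Sigma$. Along $\gamma_\om$, let $A$ be the Jacobi tensor with $A(t_1)=0$ and $A'(t_1)=I$, and put $U=A'A^{-1}\ge0$. Let $Y$ be the unstable Jacobi tensor with $Y(t_1)=I$. The Wronskian identity reads $A^T(U-U^u)Y=I$, and $|Y^{-1}|\le1$ after time $t_1$. Hence for $t\ge-1$,
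\[
|U-U^u|\le|A^{-1}|\le CD(\om_{-l,0})\le C\lambda^l.
\]
The same holds for the operator $\wt U$ defined from $\om'$.

By (G2), the two geodesics are $O(\lambda^{k/2})$-close on $[t_1,|\om_1|+1]$. Transport a parallel normal frame of $\gamma_\om$ across to $\gamma_{\om'}$, and rotate it slightly to make it normal. The new frame is parallel up to $O(\lambda^{k/2})$. In these frames, on $[t_1+1,|\om_1|+1]$, the matrices $U$ and $\wt U$ are bounded and solve
\[
U'+U^2+R=0,\qquad\wt U'+\wt U^2+\wt R=0,
\]
where $R,\wt R$ are symmetric. With $\ep=C\lambda^{k/4}$ we have $|R-\wt R|\le\ep^2$, and $|U-\wt U|\le\ep$ at time $t_1+1$. Now $U+\ep I$ solves the Riccati equation with curvature term $R-2\ep U-\ep^2I\le\wt R$. The comparison theorem for Riccati equations \cite{EH90} gives $\wt U\le U+\ep I$. By symmetry $|U-\wt U|\le\ep$, and the lemma follows.
\end{proof}

Let $w=a_1\cdots a_n$ be written in letters, and put $k_m=\min(m-1,n-m)$. For $0\le k\le k_m$, let $\phi_{m,k}$ be the infimum of $\Phi(\sigma^{m-1}\om)$ over all sequences $\om$ of letters with $\om_l=a_l$ for $|l-m|\le k$. For $k\ge1$ put $J_{m,k}=\phi_{m,k}-\phi_{m,k-1}$. By Lemma \ref{lem:var}, $0\le J_{m,k}\le C|a_m|\theta^k$. Define
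\[
Z(w)=\exp\sum_{m=1}^n\phi_{m,k_m}=\prod_{m=1}^ne^{\phi_{m,0}}\prod_{k=1}^{k_m}\big(1+(e^{J_{m,k}}-1)\big).
\]
Extend $a_1,\dots,a_n$ to a sequence $\om$ of letters, and let $\gamma$ be the $w$-segment on $\gamma_\om$. Then
\begin{equation}\label{eq:Z}
\int_\gamma\vp-C\max_m|a_m|\le\log Z(w)\le\int_\gamma\vp+C.
\end{equation}

Call $(m,k)$, for $1\le k\le k_m$, a \emph{bond}. It covers the $2k$ gaps between the letters $a_{m-k},\dots,a_{m+k}$. Expanding the product writes $Z(w)$ as a sum over sets of bonds. Let $p_0(w)$ be the contribution of the sets that cover all $n-1$ gaps. In particular $p_0(a)>0$ for each letter $a$. The weight of a bond depends only on the letters it spans. Since $S$ is free, cutting $w$ at the uncovered gaps gives
\begin{equation}\label{eq:renewal}
Z=\sum_{l\ge1}p_0^{*l}.
\end{equation}
More precisely, declare the bonds open independently, with probabilities $1-e^{-J_{m,k}}$. Then $p_0^{*l}(w)/Z(w)$ is the probability that the open bonds leave exactly $l-1$ gaps uncovered.

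We write $\|w\|=\sum_m|a_m|$. This is additive, and $|w|\le\|w\|\le2|w|$.

\begin{lem}\label{lem:perc}
For each $c_1>0$ there is $c_2>0$ such that the following holds. If $|w|$ is large and $w$ has $n\ge c_1|w|$ letters, then the probability that fewer than $c_2|w|$ gaps are uncovered is at most $e^{-c_2|w|}$.
\end{lem}

\begin{proof}
We have $\|w\|\le Cn$. Let $X$ be the number of gaps covered by open bonds with $k>R$, and let $e^{2t}=\theta^{-1/2}$. The expectation of $e^{tX}$ is at most
\[
\exp\sum_m\sum_{k>R}J_{m,k}e^{2tk}\le\exp(Cn\theta^{R/2}).
\]
Fix $R$ so large that $X\le n/4$ with probability at least $1-e^{-tn/8}$.

Let the intensity of a gap be the sum of $J_{m,k}$ over all bonds covering it. The intensities add up to at most $Cn$, so all but $n/4$ of the gaps have intensity at most $4C$. Condition on the bonds with $k>R$, and suppose $X\le n/4$. We can select $n/(5R)$ gaps that are $2R$ apart, have intensity at most $4C$, and are not yet covered. No bond with $k\le R$ covers two of them. So they remain uncovered independently, each with probability at least $e^{-4C}$. Hoeffding's inequality completes the proof.
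\end{proof}

\subsection{Pressure estimates}

For continuous $g$ and $s>P(g)$ we have
\begin{equation}\label{eq:pressure}
\sum_{w\in S}e^{-s|w|}\sup_\gamma\exp\int_\gamma g<\infty,
\end{equation}
where $\gamma$ ranges over the $w$-segments. Indeed, choose one $w$-segment for each $w$ with $T\le|w|<T+1$, and fix a small $\ep>0$. If the projections of two of them stay $\ep$-close up to time $T$, then $d(wo,w'o)\le3$. So their initial vectors form a bounded number of $(T,\ep)$-separated sets, and \eqref{eq:pressure} follows from the definition of pressure.

By \eqref{eq:Z}, \eqref{eq:renewal}, and \eqref{eq:pressure}, the series $\sum_l\big(\sum_wp_0(w)e^{-s\|w\|}\big)^l$ converges for all $s>0$. Hence $p_0(S)\le1$.

\begin{lem}\label{lem:typical}
Let $\nu$ be an ergodic equilibrium state of $\vp$ whose support contains the projection of $\xi_0$. There is $c_\nu>0$ with the following property. For every continuous $g$ and every $\ep>0$, there are arbitrarily large $T$, an integer $l\in[c_\nu T,T]$, and a set $S'\subset S$ with $p_0^{*l}(S')\ge e^{-3\ep T}$, such that
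\[
\Big|\int_\gamma g-T\int g\,d\nu\Big|\le\ep T
\]
for every $w$-segment $\gamma$ with $w\in S'$. In particular $p_0(S)=1$.
\end{lem}

\begin{proof}
Let $O$ be the projection of the ball of small radius $\delta$ about $\xi_0$. By ergodicity, $\nu(O\cap f_{-T}O)\ge\nu(O)^2/2$ for arbitrarily large $T$. An orbit segment of length $T$ starting in $O\cap f_{-T}O$ lifts to a segment that starts $\delta$-close to $\xi_0$ and ends $\delta$-close to some $w\xi_0$. Here $w\in\G_\rho$ by Lemma \ref{lem:cross}(c). After its ends are adjusted by $O(\delta)$, the lift is a $w$-segment. By (G2), two vectors with the same $w$ stay $C\delta$-close up to time $T$.

The lower local entropy of $\nu$ at a fixed radius is monotone along orbits, so it is almost everywhere constant. By the Brin--Katok formula \cite{BK83}, it tends to $h_\nu$ as the radius tends to zero. Fix $\delta$ so that it exceeds $h_\nu-\ep$ at radius $C\delta$. By the theorems of Birkhoff and Egorov, we may discard a set of measure $\nu(O)^2/4$ so that on the remaining vectors:
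\begin{itemize}
\item the time averages of $\vp$, $g$, and $1_W$ converge uniformly;
\item for large $T$, Bowen balls of order $T$ and radius $C\delta$ have measure at most $e^{-(h_\nu-\ep)T}$.
\end{itemize}
The remaining vectors of $O\cap f_{-T}O$ produce a set $S'$ of at least $\frac14\nu(O)^2e^{(h_\nu-\ep)T}$ elements $w$.

Their orbit segments spend time $\nu(W)T+o(T)$ in $W$, and the intervals between visits have length $o(T)$. By Proposition \ref{prop:free}, each $w\in S'$ has at least $\nu(W)T/3$ letters, all of length $o(T)$. Any two $w$-segments are $O(\lambda^{k_m})$-close along the $m$th letter. So the integrals of $g$ over them differ by $o(T)$, and so do those of $\vp$. This gives the assertion about $g$. Together with \eqref{eq:Z} and $h_\nu+\int\vp\,d\nu=0$, it also gives $Z(S')\ge e^{-2\ep T}$. By Lemma \ref{lem:perc}, there is $c_\nu>0$ depending only on $\nu(W)$ with
\[
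Z(S')\le2\sum_{c_\nu T\le l\le T}p_0^{*l}(S').
\]
Take the largest term. Finally, $p_0(S)^{c_\nu}\ge e^{-3\ep}$ for every $\ep>0$, so $p_0(S)=1$.
\end{proof}

\subsection{The independent representation}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
Let $\nu$ be an ergodic equilibrium state. By the pressure gap, $\nu(\Reg)=1$.

\smallskip\noindent\emph{Step 1: $\nu$ is not carried by a closed orbit.}
A regular closed orbit is hyperbolic by (G1). Its horospherical leaves are its strong stable and unstable manifolds, because the flow expands small pieces of these leaves over any given bounded piece \cite[Lemma 4.10]{CKP19}. The leaves are dense \cite[Lemma 4.6]{CKP19}, and they have local product structure near regular vectors \cite[Lemma 2.15]{CKP19}. So the orbit has a transverse homoclinic point, and it lies in a larger transitive hyperbolic basic set. On that set the unstable bundle is H\"older, and hence so is $\vp$. The equilibrium state of $\vp$ on the basic set is unique and has full support there \cite{BR75}. Thus the closed orbit carries no equilibrium state of $\vp$.

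\smallskip\noindent\emph{Step 2: $\nu$ is fully supported.}
By Step 1 we can carry out our construction with a vector $\xi_0$ that projects into $\operatorname{supp}\nu$. Then $p_0$ is a probability. Let $g\ge0$ be continuous and not identically zero. By (G2) and (G3), for each $\delta>0$ there is $w\in\G_\delta$ such that the projection of $[o,wo]$ passes $\delta$-close to a maximum of $g$. By (G4) and the convexity of \eqref{eq:three}, $G_{w,w,w}\to0$ uniformly as $\delta\to0$. So for small $\delta$, the integral of $g$ over every $w^3$-segment is at least some $c>0$.

Letters have positive $p_0$-mass. Hence, outside an event of probability $O(e^{-cl})$, a product of $l$ independent $p_0$-distributed elements contains at least $cl$ disjoint copies of $w^3$. Lemma \ref{lem:typical} with small $\ep$ gives $\int g\,d\nu>0$.

Every ergodic equilibrium state is therefore fully supported. From now on we fix one $\xi_0$, and Lemma \ref{lem:typical} applies to all of them.

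\smallskip\noindent\emph{Step 3: $p_0$ has an exponential moment.}
Choose a continuous function $g\not\equiv0$ with $0\le g\le1_W$. An ergodic equilibrium state of $\vp-g$ either is not an equilibrium state of $\vp$ or gives $g$ a positive integral. In both cases $P(\vp-g)=-4c_1<0$.

Suppose $w$ has at most $c_1|w|$ letters. Then $\int_\gamma g\le2c_1|w|$ for every $w$-segment $\gamma$, and so
\[
p_0(w)e^{c_1|w|}\le Ce^{3c_1|w|}\sup_\gamma\exp\int_\gamma(\vp-g).
\]
This is summable by \eqref{eq:pressure}. For the other $w$, Lemma \ref{lem:perc} gives $p_0(w)e^{c_2|w|/2}\le CZ(w)e^{-c_2|w|/2}$, which is also summable.

\smallskip\noindent\emph{Step 4: $\nu=\mu_{p_0}$.}
Let $g$ be Lipschitz with $\int g\,d\mu_{p_0}<0$. Bound $\int_0^\tau g(f_t\Pi\om)\,dt$ by its supremum over the sequences that agree with $\om$ on $[1-k,1+k]$. By \eqref{eq:roof2} and \eqref{eq:fellow}, this majorant has negative mean for large $k$. It also has an exponential moment. Its Birkhoff sums split into $2k+1$ sums of independent variables. By Cram\'er's bound, the probability that $\int_0^{\tau_l}g(f_t\Pi\om)\,dt\ge0$ is $O(e^{-cl})$. Lemma \ref{lem:typical} with $\ep\to0$ now gives $\int g\,d\nu\le0$. Adding constants to $\pm g$ shows that $\nu=\mu_{p_0}$. This proves uniqueness, since the ergodic components of an equilibrium state are equilibrium states.

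Finally, put $p=\sum_{l\ge1}2^{-l}p_0^{*l}$. It has an exponential moment, and it is positive on $S$ by \eqref{eq:renewal}. A $p$-sequence is obtained by grouping a $p_0$-sequence into blocks at random, which does not change the coded geodesic. Hence $\mu_p=\mu_{p_0}$ by the ergodic theorem.
\end{proof}

\section{Distortion}\label{sec:dist}

From now on $\PP=p^\Z$, with $p$ from Theorem \ref{thm:iid}. To obtain a lower bound from Lemma \ref{lem:monge}, we need the derivative of $\psi_w$ to be controlled by its size. We show that this holds for many of the products $\om_{i,j}$ on which $\psi$ has a prescribed size.

\begin{prop}\label{prop:dist}
There are $V_0,\kappa,c>0$ with the following property. Let $h>0$ be small and $N=\lfloor\kappa\log(1/h)\rfloor$. With probability at least $1-e^{-cN}$, for at least $N/2$ of the integers $j\in[1,N]$ there is $i<0$ such that $w=\om_{i,j}$ satisfies
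\[
\inf_{\Sigma^2}|\psi_w|\ge h/V_0,\qquad\|\psi_w\|_{C^1}\le V_0h.
\]
\end{prop}

The proof occupies this section. Put $N_1=\lceil\log(1/h)\rceil$ and $\cR=[-N_1,N_1]\cap\Z$. We call an event \emph{likely} if its complement has probability $O(e^{-cN_1})$. The constants are chosen in the order $\kappa,\delta,B,K,r,t_0,L,R,k_*$, and none of them depends on $h$. By Cram\'er's bound, for every $\ep>0$ there is $t$ such that the event
\begin{equation}\label{eq:cramer}
\sum_{n\in\cR,\ |\om_n|>t}|\om_n|\le\ep N_1
\end{equation}
is likely.

\subsection{The level curve}

Let $\chi_{i,j}$ be the norm of $\psi_{\om_{i,j}}$ at the point $(x_0(\sigma^i\om),x_0(\sigma^j\om))$. By \eqref{eq:chain}, \eqref{eq:contract}, and \eqref{eq:lower}, adding a factor $\om_n$ at either end multiplies $\chi_{i,j}$ by a number in $[e^{-\Lambda|\om_n|},\lambda]$. Also $e^{-\Lambda|\om_{i,j}|}\le\chi_{i,j}\le\lambda^{j-i}$.

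Take $\kappa=1/(4\Lambda\EE|\om_1|)$. Then it is likely that $\chi_{0,j}>h$ for all $j\in[1,N]$. Let $\iota(j)$ be the largest $i<0$ with $\chi_{i,j}\le h$. Then $i=\iota(j)$ lies in $\cR$ and satisfies
\begin{equation}\label{eq:level}
he^{-\Lambda|\om_{i+1}|}<\chi_{i,j}\le h.
\end{equation}
Hence $\#\iota^{-1}(i)\le1+\Lambda|\om_{i+1}|$. By \eqref{eq:cramer} there is $\delta>0$ such that the following is likely:
\begin{equation}\label{eq:delta}
\#E+\#\iota^{-1}(E)\le N/2\qquad\text{for every $E\subset\cR$ with $\#E\le4\delta N_1$.}
\end{equation}
We shall discard four sets $E_1,\dots,E_4\subset\cR$, each likely to have at most $\delta N_1$ elements.

Let $E_1$ be the set of $n\in\cR$ such that
\[
\sum_{m\in\cR,\ |m-n|\le k}|\om_m|>Bk\qquad\text{for some }k\ge1.
\]
The Hardy--Littlewood maximal inequality gives $\#E_1\le CB^{-1}\sum_{m\in\cR}|\om_m|$. Fix $B\ge1$ so that $\#E_1\le\delta N_1$ is likely. Put $K=7\Lambda B$, and fix an integer $r>9K$.

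Call $n\in\cR$ \emph{good} if $|\om_m|\le t_0+\ep_r|m-n|$ for all $m\in\cR$, and \emph{bad} otherwise. An index $m$ with $|\om_m|>t_0$ makes at most $3|\om_m|/\ep_r$ indices bad. Let $E_2$ be the set of $n\in\cR$ such that, for some $k\ge1$, more than $k/100$ bad indices lie within distance $k$ of $n$. By \eqref{eq:cramer} and the maximal inequality, we can fix $t_0$ so that $\#E_2\le\delta N_1$ is likely.

If $i<j$ are good, then Lemma \ref{lem:tame} applies to $\om_{i+1}\cdots\om_j$. Define
\[
V(w)=\|\psi_w\|_{C^r}\big/\inf_{\Sigma^2}|\psi_w|.
\]
Suppose $i'<i<j<j'$ are good, and put $v=\om_{i',i}$, $w=\om_{i,j}$, $u=\om_{j,j'}$, and $G=G_{v,w,u}$. By \eqref{eq:chain},
\[
\psi_{vwu}=(\partial_xm_{v,wu})^T\cdot(\psi_w\circ G)\cdot(\partial_ym_{w,u})(m_{v,wu},y).
\]
The two outer factors have bounded $C^r$ norms by Lemma \ref{lem:tame}, and \eqref{eq:lower} bounds their inverses. Therefore
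\begin{equation}\label{eq:V}
V(vwu)\le Ce^{\Lambda(|v|+|u|)}\,\frac{\|\psi_w\circ G\|_{C^r}}{\inf|\psi_w\circ G|}.
\end{equation}

Consider a pair $(i,j)=(\iota(j),j)$ with $i,j\notin E_1\cup E_2$. An integer $k\in[0,(j-i)/3]$ is a \emph{good depth} if $i+k$ and $j-k$ are both good. The depth $0$ is good, and at most $k/50$ of the depths in $[0,k]$ are not good.

\subsection{Balanced times}

For an interval $I=(i',j']$ and $n\ge0$, put $w^n=\om_{i'-n,j'+n}$. Define functions on $\Sigma^2$ by
\[
\Psi_0=\psi_{w^0},\qquad\Psi_{n+1}=\Psi_n\circ G_{\om_{i'-n},\,w^n,\,\om_{j'+n+1}}.
\]
Given $R\ge1$, call the time $n$ \emph{balanced} for $I$ if $\|\Psi_n\|_{C^r}\le R\sup_{\cB_{w^n}}|\Psi_n|$.

\begin{lem}\label{lem:balanced}
There are $L,R\ge1$ such that the following holds for every pair $(i,j)$ as above. Let $k$ be a good depth, larger than a fixed constant, with $V(\om_{i+k,j-k})\le e^{Kk}$. Then at least $k/(12L)$ of the times $n\le k/2-1$ are balanced for $(i+k,j-k]$.
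\end{lem}

\begin{proof}
Choose greedily times $0=n_0<\dots<n_s\le k/2-1$, at least $L$ apart, such that each $k-n_l$ is a good depth. For large $k$ we have $s\ge k/(3L)$. Put $X_l=\|\Psi_{n_l}\|_{C^r}$.

Consider step $l$. Write $w=w^{n_{l-1}}$, $w^{n_l}=vwu$, $\Psi=\Psi_{n_{l-1}}$, and $G=G_{v,w,u}$, so that $\Psi_{n_l}=\Psi\circ G$. By Lemma \ref{lem:tame}, all derivatives of $G$ of orders $1,\dots,r$ are at most $2Qe^{-L}$. In particular $X_l\le Q'X_{l-1}$, where $Q'\ge1$ does not depend on $L$.

Call the step \emph{short} if $|v|+|u|\le24BL$. Since $i,j\notin E_1$, the lengths added in all steps total at most $2Bk$. So at most $k/(12L)\le s/4$ steps are not short. For a short step, the set $G(\cB_{vwu})=G_{a_*v,w,ua_*}(\Sigma^2)$ contains a ball $B(z,\ep)$, where $\ep\in(0,1)$ depends only on $L$ and the earlier constants. Let $\Psi^z$ be the Taylor polynomial of $\Psi$ at $z$ of degree $r-1$. On $G(\Sigma^2)$, the derivative of order $m\le r$ of $\Psi-\Psi^z$ is at most $C(Qe^{-L})^{r-m}X_{l-1}$. In the chain rule it is multiplied by $m$ derivatives of $G$. Hence
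\[
\|(\Psi-\Psi^z)\circ G\|_{C^r}\le Ce^{-rL}X_{l-1},
\]
with $C$ independent of $L$. Next, let $0<t\le\ep$. Taylor's theorem on $B(z,t)$ and the equivalence of norms on polynomials bound the coefficients of $\Psi^z$ by
\[
CtX_{l-1}+Ct^{1-r}\sup_{B(z,t)}|\Psi|.
\]
Take $t=\min(\ep,e^{-rL})$. After increasing $Q'$, still independently of $L$, we obtain
\[
X_l\le Q'e^{-rL}X_{l-1}+R'\sup_{\cB_{vwu}}|\Psi_{n_l}|
\]
for some $R'=R'(L)\ge1$. Fix $L$ with $2Q'\le e^{rL/6}$, and put $R=2R'$. If the step is short and $n_l$ is not balanced, then $X_l\le2Q'e^{-rL}X_{l-1}$.

Suppose fewer than $s/4$ of the times $n_l$ are balanced. Then at least $s/2$ steps are of this last kind, and
\[
X_s/X_0\le(2Q')^se^{-rLs/2}\le e^{-rLs/3}\le e^{-rk/9}<e^{-Kk}.
\]
But $X_s\ge\inf|\Psi_0|\ge e^{-Kk}X_0$, a contradiction.
\end{proof}

\subsection{Flattening}

Call the time $n$ \emph{flattening} for $I$ if $\inf|\Psi_{n+1}|\ge\|\Psi_n\|_{C^r}/(2R)$. At a balanced time, $|\Psi_n|\ge\|\Psi_n\|_{C^r}/(2R)$ within distance $1/(2R)$ of some point of $\cB_{w^n}$. Apply Lemma \ref{lem:dense} with $\ep=1/(2R)$. Given the factors of $w^n$, a balanced time is flattening with probability at least $(\min_\cE p)^2>0$.

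For $I=(i',j']$, let $F(I,k)$ be the event that at least $k/(12L)$ of the times $n\le k/2-1$ are balanced for $I$ and none of these times is flattening. It depends only on the $\om_n$ with $i'-k<n\le j'+k$. There is $c_3>0$ such that
\[
\PP\big(F(I,k)\mid\om_n,\ n\in I\big)\le e^{-2c_3k}.
\]

These events involve both ends of $I$, so they are not adapted to a single filtration. We split each of them in two. Let $F^-(I,k)$ be the event that
\[
\PP\big(F(I,k)\mid\om_n,\ n\le j'\big)>e^{-c_3k},
\]
and let $F^+(I,k)=F(I,k)\setminus F^-(I,k)$. The event $F^-(I,k)$ depends only on the $\om_n$ with $i'-k<n\le j'$. Markov's inequality and independence give
\[
\PP\big(F^-(I,k)\mid\om_n,\ n>i'\big)\le e^{-c_3k},\qquad
\PP\big(F^+(I,k)\mid\om_n,\ n\le j'\big)\le e^{-c_3k}.
\]

Call $I=(i',j']$ \emph{$k$-relevant} if $h\le D(\om_{i',j'})\le he^{2Kk}$. By \eqref{eq:contract}, at most $2Kk+1$ intervals with a given right endpoint are $k$-relevant, and the same holds for a given left endpoint. Given $k_*$, define two more sets:
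\begin{itemize}
\item $E_3$ is the set of $j\in\cR$ such that $F^+(I,k)$ occurs for some $k\ge k_*$ and some $k$-relevant $I$ with right endpoint $j-k$;
\item $E_4$ is the set of $i\in\cR$ such that $F^-(I,k)$ occurs for some $k\ge k_*$ and some $k$-relevant $I$ with left endpoint $i+k$.
\end{itemize}

\begin{lem}\label{lem:marks}
If $k_*$ is large, then it is likely that $\#E_3\le\delta N_1$ and $\#E_4\le\delta N_1$.
\end{lem}

\begin{proof}
Let $A(j,k)$ be the event that $k$ witnesses $j\in E_3$. It is determined by $(\om_n)_{n\le j}$. Given $(\om_n)_{n\le j-k}$, its probability is at most $(2Kk+1)e^{-c_3k}\le e^{-c_3k/2}$. So if the intervals $(j_l-k_l,j_l]$ are disjoint, then all the events $A(j_l,k_l)$ occur with probability at most $\prod_le^{-c_3k_l/2}$.

Selecting greedily from the right, we cover $E_3$ by disjoint intervals $(j_l-k_l,j_l]$ for which these events occur. Summing over all such families gives
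\[
\EE e^{c_3\#E_3/4}\le\Big(1+\sum_{k\ge k_*}e^{-c_3k/4}\Big)^{2N_1+1}.
\]
For large $k_*$, Markov's inequality gives the claim for $E_3$. Reversing the order of the indices gives it for $E_4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dist}]
We take $k_*$ large enough for Lemmas \ref{lem:balanced} and \ref{lem:marks}, and large enough to absorb the constants $C$ below, which do not depend on it. Assume all the likely events above. By \eqref{eq:delta}, for at least $N/2$ values of $j$, neither $j$ nor $i=\iota(j)$ lies in $E_1\cup\dots\cup E_4$. Fix such a pair. From $e^{-\Lambda B(j-i)}\le\chi_{i,j}\le h$ we see that $j-i\to\infty$ as $h\to0$.

Say that a good depth $k$ is \emph{controlled} if $V(\om_{i+k,j-k})\le e^{Kk}$. There is a good depth $k\in[(j-i)/4,(j-i)/3]$. It is controlled, since Lemma \ref{lem:tame} and \eqref{eq:lower} give
\[
V(\om_{i+k,j-k})\le Qe^{\Lambda B(j-i)}\le Qe^{4\Lambda Bk}\le e^{Kk}.
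\]

Now let $k\ge k_*$ be any controlled depth, and put $I=(i+k,j-k]$. We have $h<\chi_{i+k,j-k}\le he^{2\Lambda Bk}$, so $I$ is $k$-relevant. Since $j\notin E_3$ and $i\notin E_4$, the event $F(I,k)$ does not occur. By Lemma \ref{lem:balanced}, some time $n\le k/2-1$ is flattening for $I$. Choose a good depth $k'\in[k/3,k/2]$. Then $k-k'\ge n+1$, and Lemma \ref{lem:tame} gives
\[
\|\Psi_{k-k'}\|_{C^r}\le C\|\Psi_n\|_{C^r}\le2CR\inf|\Psi_{k-k'}|.
\]
By \eqref{eq:V}, $V(\om_{i+k',j-k'})\le Ce^{2\Lambda Bk}\le Ce^{6\Lambda Bk'}\le e^{Kk'}$. So $k'$ is controlled.

Repeating this step, we reach a controlled depth in $[k_*/3,k_*)$. One more application of \eqref{eq:V} bounds $V(\om_{i,j})$ by a constant. Since $he^{-\Lambda B}\le\chi_{i,j}\le h$ by \eqref{eq:level}, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

By Theorem \ref{thm:iid}, it remains to show that $\mu_p$ mixes exponentially. We write $d\zeta$ and $d\eta$ for the laws of the past and the future.

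\subsection{An uncertainty principle}

\begin{prop}\label{prop:fup}
There are $C,c>0$ such that, for $|b|\ge1$ and every measurable $F$ with $|F|\le1$,
\[
\int\Big|\int e^{\ii b\Theta(\zeta,\eta)}F(\eta)\,d\eta\Big|^2d\zeta\le C|b|^{-c}.
\]
\end{prop}

\begin{proof}
We may assume that $b$ is large and positive. Put
\[
\Delta(\zeta,\zeta';\eta,\eta')=\Theta(\zeta,\eta)+\Theta(\zeta',\eta')-\Theta(\zeta,\eta')-\Theta(\zeta',\eta).
\]
This is a limit of the quantities in Lemma \ref{lem:monge}. So $|\Delta|\le D(\om_{i,j})$ if $(\zeta,\eta)$ and $(\zeta',\eta')$ both agree with $\om$ on $(i,j]$, where $i\le0<j$.

\smallskip\noindent\emph{Step 1: active pairs.}
Let $\delta\in(0,1)$, and let $\cE\subset S$ be a finite set containing $a_*$. Call a pair $(i,j)$ with $i\le0<j$ \emph{active} if $bD(\om_{i,j})\le1$ and there are $v,u,v',u'\in\cE$ with the following property. Whenever $(\zeta,\eta)$ and $(\zeta',\eta')$ agree with $\om$ on $(i,j]$ and have the entries $(v,u)$ and $(v',u')$, respectively, at the places $(i,j+1)$, we have
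\begin{equation}\label{eq:active}
\delta\le b\Delta(\zeta,\zeta';\eta,\eta')\le1.
\end{equation}
Call $j$ active if some pair $(i,j)$ is active.

Apply Proposition \ref{prop:dist} with $h=c_0/(V_0b)$. We claim that all the pairs it provides are active, for suitable $\delta$ and $\cE$ independent of $b$. Let $w=\om_{i,j}$ be such a product. Then $bD(w)\le1$. Let $z$ be the center of a ball of fixed radius in $\cB_w$. Choose unit vectors $e_1,e_2$ with $\langle e_1,\psi_w(z)e_2\rangle\ge h/V_0$, and put $z'=z+s(e_1,e_2)$. Here $s>0$ is small in terms of $V_0$ and that radius. Lemma \ref{lem:dense} provides $v,u,v',u'$ in a fixed finite set such that the images of $G_{v,w,u}$ and $G_{v',w,u'}$ lie within $s^2$ of $z$ and $z'$. Since $\|\psi_w\|_{C^1}\le V_0h$, Lemma \ref{lem:monge} gives
\[
\Delta\ge s^2h/V_0-Cs^3V_0h\ge s^2h/(2V_0).
\]
This proves the claim. Thus, with probability at least $1-e^{-cN}$, at least $N/2$ of the $j\in[1,N]$ are active, where $N\ge c\log b$.

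Put $\ep=\delta/100$ and $p_*=\min_\cE p$. Choose an integer $L$ with $\lambda^L\le\ep$, and put $\vartheta=\ep^2p_*^L$.

\smallskip\noindent\emph{Step 2: a submartingale.}
For $j\ge1$ let $\eta^j=(\om_1,\dots,\om_j,a_*,a_*,\dots)$, and define
\[
F_j(\zeta)=\EE\big[e^{\ii b\Theta(\zeta,\eta)}F(\eta)\mid\om_1,\dots,\om_j\big],\qquad
\wt F_j(\zeta)=e^{-\ii b\Theta(\zeta,\eta^j)}F_j(\zeta).
\]
For $i\le0$, let $H_{i,j}(\om)$ be the least number $H$ such that
\begin{equation}\label{eq:H}
|\wt F_j(\zeta)|\le H,\qquad|\wt F_j(\zeta)-\wt F_j(\zeta')|\le4bD(\zeta_{n,0}\,\om_{0,j})\,H
\end{equation}
whenever $n\le i$, the past $\zeta$ agrees with $\om$ on $(i,0]$, and $\zeta'$ agrees with $\zeta$ on $(n,0]$. This number depends only on $\om_{i+1},\dots,\om_j$, and it is nondecreasing in $i$. The bound on $|\Delta|$ gives $H_{i,j}\le1$.

Let $\cF_j$ be the $\sigma$-algebra generated by $(\om_n)_{n\le j}$. For $l\ge1$ we have
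\[
\wt F_j(\zeta)=\EE\big[e^{\ii b(\Theta(\zeta,\eta^{j+l})-\Theta(\zeta,\eta^j))}\wt F_{j+l}(\zeta)\mid\om_1,\dots,\om_j\big].
\]
When $\zeta$ is replaced by $\zeta'$ as in \eqref{eq:H}, the exponential changes by at most $bD(\zeta_{n,0}\om_{0,j})$. Also $D(\zeta_{n,0}\om_{0,j+l})\le\lambda D(\zeta_{n,0}\om_{0,j})$ and $1+4\lambda\le2$. So the first inequality in \eqref{eq:H} holds with $H=\EE[H_{i,j+l}\mid\cF_j]$, and the second holds with half of this value.

Let $i_j$ be the largest $i\le0$ with $bD(\om_{i,j})\le\ep$. It is $\cF_j$-measurable and nondecreasing in $j$. Therefore $Y_j=H_{i_j,j}^2$ is a submartingale for $(\cF_j)$, with values in $[0,1]$. Say that there is a \emph{gain} at $j$ if
\[
Y_j\le(1-\vartheta)\,\EE[Y_{j+L}\mid\cF_j].
\]
This event is determined by the $\om_n$ with $i_j<n\le j$.

\smallskip\noindent\emph{Step 3: activity produces gains.}
Suppose $(i,j)$ is active, with $v,u,v',u'$ as in Step 1. Keep $\om_{i+1},\dots,\om_j$ fixed and let the other coordinates vary. We claim that there is a gain at $j$ whenever $\om_i=v$, or else there is a gain at $j$ whenever $\om_i=v'$.

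Since $\delta\le bD(\om_{i,j})\le1$, we always have $i_j<i\le i_{j+L}$. So $H:=Y_{j+L}^{1/2}$ is a function of $\om_{j+1},\dots,\om_{j+L}$ alone. In this step, $\EE$ averages over these $L$ coordinates. Put $m=(\EE H^2)^{1/2}$.

If the claim fails, then $Y_j>(1-\vartheta)m^2$ for some past with $v$ at place $i$, and for some past with $v'$ at place $i$. In particular $m>0$. By Step 2, the second inequality in \eqref{eq:H} holds with the constant $m/2$, so $Y_j$ is determined by the first. Hence there are pasts $\zeta$ and $\zeta'$ that agree with $\om$ on $(i,0]$, have $v$ and $v'$ at place $i$, and satisfy
\[
|F_j(\zeta)|^2>(1-\vartheta)m^2,\qquad|F_j(\zeta')|^2>(1-\vartheta)m^2.
\]
Since $\EE F_{j+L}(\zeta)=F_j(\zeta)$ and $|F_{j+L}(\zeta)|\le H$, we get
\[
\EE|F_{j+L}(\zeta)-F_j(\zeta)|^2\le\vartheta m^2,\qquad\EE\big(H-|F_{j+L}(\zeta)|\big)^2\le\vartheta m^2,
\]
and likewise for $\zeta'$. The atom $(\om_{j+1},\dots,\om_{j+L})=(u,a_*,\dots,a_*)$ has probability at least $p_*^L$. So on this atom $|F_{j+L}-F_j|\le\ep m$ at both $\zeta$ and $\zeta'$, and $H\le2m$. Moreover \eqref{eq:H} gives
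\[
|\wt F_{j+L}(\zeta)-\wt F_{j+L}(\zeta')|\le4\lambda^LH\le8\ep m.
\]
With $\eta=(\om_1,\dots,\om_j,u,a_*,a_*,\dots)$, it follows that
\[
\big|F_j(\zeta)-e^{\ii b(\Theta(\zeta,\eta)-\Theta(\zeta',\eta))}F_j(\zeta')\big|\le10\ep m.
\]
The same holds for the future $\eta'$ that has $u'$ in place of $u$. Subtract the two inequalities and use $|F_j(\zeta')|\ge m/2$. This gives $|e^{\ii b\Delta(\zeta,\zeta';\eta,\eta')}-1|\le40\ep$. By \eqref{eq:active}, the left side is at least $\delta/2=50\ep$. This contradiction proves the claim.

\smallskip\noindent\emph{Step 4: counting gains.}
Reveal the whole future, and then $\om_0,\om_{-1},\dots$ one at a time. Each $-i_j$ is a stopping time. Let $\mathcal G_j$ be the information revealed at that time, so that $\mathcal G_{j+L}\subset\mathcal G_j$. Activity of $j$ and gain at $j$ are both $\mathcal G_j$-measurable.

Whether $(i,j)$ is active is known just before $\om_i$ is revealed, and activity implies $i\le i_{j+L}$. Applying Step 3 to the first active pair $(i,j)$ that appears, we obtain
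\[
\PP(\text{gain at }j\mid\mathcal G_{j+L})\ge p_*\,\PP(j\text{ is active}\mid\mathcal G_{j+L}).
\]
Apply Azuma's inequality to the variables $1_{\{\text{gain at }j\}}-p_*1_{\{j\text{ is active}\}}$, with $j$ decreasing along each residue class modulo $L$. Together with Step 1, this shows that there are at least $p_*N/4$ gains in $[1,N]$, outside an event of probability $O(e^{-cN})$.

Let $n_j$ be the number of gains in $[j,N]$. We claim that $Y_j\le\EE[(1-\vartheta)^{n_j/L}\mid\cF_j]$. This is clear for $j>N$, and it follows for smaller $j$ by downward induction. If there is a gain at $j$, pass to $j+L$ and use $n_j\le n_{j+L}+L$. Otherwise pass to $j+1$ by the submartingale property. The integral in the proposition is at most $\EE Y_1\le\EE(1-\vartheta)^{n_1/L}\le Ce^{-cN}$.
\end{proof}

\subsection{Transfer operators}

Give the space of futures the metric $\lambda^n$, where $n$ is the number of initial coordinates on which two futures agree. On the space of bounded Lipschitz functions define
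\[
\cL_sF(\eta)=\sum_{w\in S}p(w)e^{-s\tau(w,\eta)}F(w,\eta),\qquad\|F\|_b=\|F\|_\infty+\frac{\Lip F}{1+|b|}.
\]
By \eqref{eq:roof2} and the exponential moment, there is $\ep_0\in(0,1)$ such that $\cL_s$ is holomorphic for $\operatorname{Re}s>-2\ep_0$, and $\|\cL_s\|_b\le C$ for $|s-\ii b|\le\ep_0$.

\begin{prop}\label{prop:resolvent}
There are $\ep,C>0$ such that $(1-\cL_s)^{-1}$ is holomorphic on $|\operatorname{Re}s|\le\ep$, except for a simple pole at $0$ with residue $F\mapsto\EE F/\EE\tau$. For $|s|\ge1$ in this strip, its norm is at most $C|s|^C$.
\end{prop}

\begin{proof}
By \eqref{eq:roof2} and independence,
\[
\Lip(\cL_{\ii b}^nF)\le|b|\,\|F\|_\infty+\lambda^n\Lip F,\qquad\|\cL_{\ii b}^nF\|_\infty\le\|F\|_{L^1}+\lambda^n\Lip F.
\]
Hence $\|\cL_{\ii b}^n\|_b\le C$, and
\begin{equation}\label{eq:LY}
\|\cL_{\ii b}^{2n}F\|_b\le C\|F\|_{L^1}+C(1+|b|)\lambda^n\|F\|_b.
\end{equation}

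Let $|b|$ be large and $n=\lceil\log|b|\rceil$, so that $\lambda^n\le|b|^{-2}$. Use \eqref{eq:roof1}, and replace $F$ by a function of its first $n$ coordinates. This gives
\[
\cL_{\ii b}^nF(\eta)=\int e^{-\ii b\Theta(\zeta,\eta)}F^\flat(\zeta)\,d\zeta+O(|b|^{-1}\|F\|_b)
\]
for a function $F^\flat$ with $|F^\flat|\le\|F\|_\infty$. By duality and Proposition \ref{prop:fup}, $\|\cL_{\ii b}^nF\|_{L^1}\le C|b|^{-c}\|F\|_b$. So \eqref{eq:LY} gives $\|\cL_{\ii b}^{3n}\|_b\le e^{-cn}$. The same estimate, with the same $n$, holds at $\ii b'$ for $|b'-b|\le1$.

The function $s\mapsto\log\|\cL_s^{3n}\|_b$ is subharmonic on the disc $|s-\ii b|\le\ep_0$. It is at most $Cn$ on the disc, and at most $-cn$ on the vertical diameter. In either half-disc, the harmonic measure of the diameter tends to $1$ at the center. So there is $\ep>0$, independent of $b$, such that $\|\cL_s^{3n}\|_b\le1/2$ for $|s-\ii b|\le\ep$. For these $s$ we get $\|(1-\cL_s)^{-1}\|_b\le2\sum_{k<3n}C^k\le|b|^C$.

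Now let $b\ne0$ be arbitrary. The unit ball of our space is relatively compact in $L^1$. By \eqref{eq:LY} and Hennion's theorem \cite{Hen93}, $\cL_{\ii b}$ has essential spectral radius less than $1$. Suppose $\cL_{\ii b}F=F$ with $F\ne0$. Then $|F|\le\cL_0^n|F|\to\EE|F|$, so $|F|$ is constant. Hence $e^{-\ii b\tau}F=F\circ\sigma$, and $\cL_{\ii kb}F^k=F^k$ for all $k\ge1$. For large $k$ this contradicts the estimate above. So $1-\cL_{\ii b}$ is invertible.

Finally, $\cL_0$ has the simple eigenvalue $1$, with projection $\EE$, and the rest of its spectrum has modulus at most $\lambda$. The perturbed eigenvalue is $1-s\,\EE\tau+O(s^2)$. Compactness in the remaining bounded range of $b$ completes the proof.
\end{proof}

\subsection{Decay of correlations}

We finish with the Laplace transform argument of \cite{Pol85,Dol98}. Let $g_1,g_2$ be smooth with $\int g_1\,d\mu_p=0$. Put
\[
\cC(t)=\int g_1\cdot(g_2\circ f_t)\,d\mu_p,\qquad\widehat\cC(s)=\int_0^\infty e^{-st}\cC(t)\,dt.
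\]
For the moment, normalize both functions to have $C^1$ norm at most $1$. Decrease $\ep$ so that $\ep<1$ and $\EE e^{6\ep|\om_1|}\le2$. Define
\[
A_s(\om)=\int_0^{\tau}e^{st}g_1(f_t\Pi\om)\,dt,\qquad B_s(\om)=\int_0^{\tau}e^{-st}g_2(f_t\Pi\om)\,dt.
\]
For $0<\operatorname{Re}s\le\ep$, splitting orbits at the times $\tau_n$ gives
\[
(\EE\tau)\,\widehat\cC(s)=\EE\int_0^\tau\!\!\int_t^\tau e^{-s(t'-t)}g_1(f_t\Pi\om)g_2(f_{t'}\Pi\om)\,dt'dt+\sum_{n\ge1}\EE\big[A_s\,e^{-s\tau_n}\,B_s\circ\sigma^n\big].
\]
The first term is holomorphic and bounded on the strip $|\operatorname{Re}s|\le\ep$.

Write $B_s=\sum_{k\ge0}B_s^k$, where $B_s^0+\dots+B_s^k=\EE[B_s\mid\om_n,\ n>-k]$. Since $\tau$ depends only on the future, \eqref{eq:fellow} gives $\|B_s^k\|_{L^3}\le C\lambda^k$ on the strip. Also $\|A_s\|_{L^3}\le C$ and $\|e^{\ep\tau_k}\|_{L^3}\le2^k$. So the terms with $n\le k$ contribute at most $C\sum_kk(2\lambda)^k$, and their sum is holomorphic on the strip.

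If $n>k$, then $e^{-s\tau_n}B_s^k\circ\sigma^n$ depends only on the future. We may therefore replace $A_s$ by $\bar A_s(\eta)=\int A_s(\zeta,\eta)\,d\zeta$. The term becomes $\EE[\cL_s^{n-k}\bar A_s\cdot e^{-s\tau_k}B_s^k\circ\sigma^k]$, and these terms add up to
\[
\EE\Big[(1-\cL_s)^{-1}\cL_s\bar A_s\cdot\sum_{k\ge0}e^{-s\tau_k}B_s^k\circ\sigma^k\Big].
\]
On the strip, the last series is holomorphic and bounded in $L^1$. By \eqref{eq:roof2}, \eqref{eq:fellow}, and the exponential moment, $\cL_s\bar A_s$ is holomorphic with values in the Lipschitz functions, with norm $O(1+|s|)$. There is no pole at $0$, because $\EE\cL_0\bar A_0=(\EE\tau)\int g_1\,d\mu_p=0$. By Proposition \ref{prop:resolvent}, $\widehat\cC$ extends holomorphically to $\operatorname{Re}s\ge-\ep$. Undoing the normalization, we find an integer $m$ such that on this half-plane
\[
|\widehat\cC(s)|\le C(1+|s|)^{m-2}\|g_1\|_{C^1}\|g_2\|_{C^1}.
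\]

Let $X$ be the generator of the flow, and let $\cC_l$ be the correlation function of $g_1$ and $(X+1)^lg_2$. Integration by parts gives
\[
\widehat\cC(s)=\sum_{l<m}\frac{\cC_l(0)}{(s+1)^{l+1}}+\frac{\widehat\cC_m(s)}{(s+1)^m}.
\]
The finite sum is the Laplace transform of a polynomial times $e^{-t}$. The last term is $O(|s|^{-2})$, so it can be inverted along $\operatorname{Re}s=-\ep$. Therefore
\[
|\cC(t)|\le Ce^{-\ep t}\|g_1\|_{C^1}\|g_2\|_{C^{m+1}}.
\]

For $\alpha$-H\"older functions $g_1,g_2$, mollify both at scale $\delta$ and subtract the mean of the first. The left side of the inequality in Theorem \ref{thm:A} is then at most
\[
C\big(\delta^\alpha+\delta^{-m-2}e^{-\ep t}\big)\|g_1\|_{C^\alpha}\|g_2\|_{C^\alpha}.
\]
The choice $\delta=e^{-\ep t/(m+3)}$ proves Theorem \ref{thm:A}.\qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

By Theorem \ref{thm:iid}, the flow with the measure $\mu_\vp$ is a factor of the suspension of $(S^\Z,\sigma,\PP)$ with roof $\tau$. Put $\bar g(\om)=\int_0^\tau g(f_t\Pi\om)\,dt$. The functions $\bar g$ and $\tau-\EE\tau$ have mean zero and finite moments of all orders. By \eqref{eq:roof2} and \eqref{eq:fellow}, each is within $O(e^{-ck})$ in $L^2$ of a function of $\om_{-k},\dots,\om_k$. Functions of an independent, identically distributed sequence with this property satisfy the central limit theorem \cite[Theorem 21.1]{Bil68}.

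By \cite[Theorem 1.1]{MT04}, a bounded observable of mean zero on a suspension flow satisfies the central limit theorem provided that the roof is square integrable and that both the roof and the induced observable satisfy it for the base map. This proves Theorem \ref{thm:B}.\qed

\end{document}
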